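\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{thmA}{Theorem 3.1}
\newtheorem*{thmB}{Theorem 3.4}
\newtheorem*{corC}{Corollary 3.5}
\newtheorem*{thmD}{Theorem 3.6}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\title{Property (T) and the quasi-isometry invariance of group splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if $A,B$ are infinite Kazhdan groups and $C$ is a finitely generated virtually nilpotent group, then every group quasi-isometric to $A*_CB$ splits over a group quasi-isometric to $C$. More generally, graphs of groups with such edge groups are quasi-isometrically rigid whenever the vertex groups satisfy a linear isoperimetric inequality for cochains of degree $0$ and $1$. Nothing is assumed about dimension, finiteness properties, curvature or the distortion of the edge groups. In this generality uniformly embedded nilpotent groups can coarsely separate the vertex groups. The usual separation arguments are replaced by an integer index for operators on nilpotent groups.
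\end{abstract}

\maketitle

\section{Introduction}

Which splittings of a group can be seen in its large-scale geometry? Splittings over finite groups can, by Stallings' theorem \cite{St}. Papasoglu \cite{P2} proved the same for splittings of one-ended finitely presented groups over two-ended groups, with virtual surface groups as the only exception. He asked whether this continues to hold for $\Z^n$ (see \cite{Ka}).

For larger edge groups the known results need geometric information about the pieces. Kapovich and Leeb \cite{KL} treated Haken 3-manifolds; see \cite{MN} for a recent extension. Papasoglu \cite{P1} and Mosher, Sageev and Whyte \cite{MSW1,MSW2} treated graphs of coarse $PD(n)$ groups. Margolis \cite{M} treated coarse $PD(n)$ edge groups in groups of type $FP_{n+1}$, when the complementary components are essential in a homological sense. Bensaid, Genevois and Tessera \cite{BGT1} showed that vertex groups are preserved if they cannot be coarsely separated by sets of subexponential growth and the edge groups grow subexponentially in the ambient metric.

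The main difficulty, as pointed out in \cite{MSW2}, is to show that quasi-isometries preserve vertex spaces. In this paper we deduce this from an analytic hypothesis, of which property (T) is the main example.

We call a finitely generated group \emph{expanding} if it is non-amenable and every summable 1-cochain on its Cayley graph which is almost closed is close to a coboundary, with a linear bound (Definition 1.1). This property is a quasi-isometry invariant. Infinite Kazhdan groups are expanding. So are products of two non-amenable groups and mapping class groups of closed surfaces of genus at least 3.

We write $\pi_1(\Gamma,\A)$ for the fundamental group of a finite graph of groups with at least one edge. All vertex and edge groups, and all groups whose quasi-isometry type is discussed, are assumed to be finitely generated.

\begin{thmA}
Let $G=\pi_1(\Gamma,\A)$ and $G'=\pi_1(\Gamma',\A')$, where all vertex groups are expanding and all edge groups are virtually nilpotent. Then a quasi-isometry $G\to G'$ sends each vertex space to within Hausdorff distance $D$ of a vertex space, where $D$ depends only on the graphs of groups and the quasi-isometry constants.
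\end{thmA}

\begin{thmB}
Let $G=\pi_1(\Gamma,\A)$, where all vertex groups are expanding and all edge groups are virtually nilpotent. If $H$ is quasi-isometric to $G$, then $H$ has a non-trivial decomposition $H=\pi_1(\Delta,\B)$ in which each edge group is quasi-isometric to an edge group of $\Gamma$, and each vertex group is quasi-isometric to a vertex or edge group of $\Gamma$. Every vertex group of $\Gamma$ occurs, up to quasi-isometry.
\end{thmB}

\begin{corC}
Let $A,B$ be infinite Kazhdan groups and let $C$ be virtually nilpotent. Every group quasi-isometric to $A*_CB$ or to $A*_C$ splits over a virtually nilpotent group quasi-isometric to $C$.
\end{corC}

A concrete case is the double of $SL_n(\Z)$, $n\geq3$, along its upper triangular subgroup. Here the vertex groups are not Poincar\'e duality groups, and the edge group is exponentially distorted and has the same virtual cohomological dimension as the vertex groups.

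Some restriction on $C$ is needed. There are Kazhdan groups $A$ for which $A*_A=A\times\Z$ is quasi-isometric to a Kazhdan group (\cite[\S3.6]{BHV}), and Kazhdan groups do not split.

For a single splitting it is enough to have an expanding subgroup on each side of the edge. The rest of the group can be arbitrary.

\begin{thmD}
Suppose that $G$ splits over a virtually nilpotent group $C$, and let $e$ be the corresponding edge of the Bass--Serre tree. Suppose that the stabilizer of each endpoint of $e$ has an expanding subgroup containing $C$. If $f:G\to H$ is a quasi-isometry, then $f(C)$ is at finite Hausdorff distance from a virtually nilpotent codimension-one subgroup of $H$. In particular a finite index subgroup of $H$ splits over a virtually polycyclic group.
\end{thmD}

We do not settle the question about $\Z^n$ for arbitrary vertex groups.

The customary proof of a statement like Theorem 3.1 shows that no uniformly embedded copy of an edge group can coarsely separate a vertex group. That is false for expanding groups: horospheres separate the cocompact lattices of $Sp(n,1)$, which are Kazhdan for $n\geq2$. We argue instead as follows. A slowly varying function on an edge space gives an almost closed 1-cochain on the tree of spaces. If the vertex groups are expanding, all almost closed cochains come from such functions, up to coboundaries and small errors. A quasi-isometry therefore acts linearly on functions on the union of the edge spaces, and this action nearly preserves integrality. On a nilpotent group an operator of this kind acts at large scales as multiplication by an integer. We obtain an integer for each pair of edges, and when it is non-zero one edge space lies in a bounded neighborhood of the image of the other.

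Several ingredients are borrowed. Definition 1.1 is a version for infinite graphs of the coboundary expansion of Linial--Meshulam and Gromov \cite{LM,G2}. Bader and Sauer \cite{BS} derive inequalities of this kind from property (T) by means of the fixed point theorem of \cite{BGM}, and Proposition 1.2 follows that route. The idea of transporting cohomology along a quasi-isometry with the help of amenability is Shalom's \cite{Sh}. The subgroup in Theorem 3.6 is produced by a counting of types as in \cite{P1}.

Section 1 contains the facts about expanding groups. In section 2 we construct the index, and in section 3 we apply it to graphs of groups. In section 4 we observe that Question 2 of \cite{P1} has a negative answer, and we list some open problems.

\section{Preliminaries}

We identify a graph with its set of vertices and give each edge length 1. Except in Proposition 1.5 and its application, graphs have bounded valence. We write $N_r$ for $r$-neighborhoods and $d_{\rm Haus}$ for Hausdorff distance. The notation $a\lesssim b$ means $a\leq Mb$, where $M$ depends only on the graphs, the exponent $p$ below and the quasi-isometry constants involved. A subgroup has \emph{codimension one} if the quotient of the Cayley graph by it has more than one end.

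A \emph{cochain} on a graph $Y$ is an antisymmetric real function $z$ on the oriented edges. For a path $\gamma$, we let $z(\gamma)$ be the sum of $z$ along $\gamma$. A function $u$ on $Y$ has coboundary $du(xy)=u(y)-u(x)$. For $1\leq p<\infty$ we write $\|\cdot\|$ or $\|\cdot\|_p$ for the $\ell^p$ norm of a function or a cochain. We put
\[
\kappa_\ell(z)=\Big(\sum_\gamma|z(\gamma)|^p\Big)^{1/p},\qquad \rho(z)=\|\dist(z,\Z)\|,
\]
where $\gamma$ ranges over the closed paths of length at most $\ell$. Thus $\kappa_\ell$ measures the failure of $z$ to be closed, and $\rho$, which we also use for functions, measures its failure to be integral.

Let $\psi:Y\to Y'$ be a quasi-isometry. For each edge $xy$ choose a path of uniformly bounded length from $\psi x$ to $\psi y$, and let $\psi^*z(xy)$ be the sum of $z$ along it. Each edge of $Y'$ is used a bounded number of times. Hence for each $\ell$ there is an $\ell'$ such that
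\begin{equation}\tag{1.1}
\begin{gathered}
\psi^*du=d(u\circ\psi),\qquad \|\psi^*z\|\lesssim\|z\|,\\
\rho(\psi^*z)\lesssim\rho(z),\qquad \kappa_\ell(\psi^*z)\lesssim\kappa_{\ell'}(z).
\end{gathered}
\end{equation}
A composite of two such pull-backs is a pull-back by the composite map.

Suppose that $\theta:Y\to Y$ is a quasi-isometry moving points a bounded distance. Let $u(x)$ be the sum of $z$ along a geodesic from $x$ to $\theta x$. Each value of $\theta^*z-z-du$ is the sum of $z$ around a short closed path, so for some $\ell'$
\begin{equation}\tag{1.2}
\|\theta^*z-z-du\|\lesssim\kappa_{\ell'}(z).
\end{equation}
If $z$ is supported in a ball, (1.2) only requires the bound on displacement in a sufficiently large concentric ball. One takes $u=0$ outside that ball.

\begin{definition}
A group is \emph{expanding} if there are $\ell,M$ such that on its Cayley graph, for $p=1$,
\begin{itemize}
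\item[(E0)] $\|u\|\leq M\|du\|$ for every summable function $u$;
\item[(E1)] $\inf_{u\in\ell^1}\|z-du\|\leq M\kappa_\ell(z)$ for every summable cochain $z$.
\end{itemize}
\end{definition}

Condition (E0) is non-amenability. By (1.1) and (1.2), condition (E1) is also invariant under quasi-isometries, so the generating set does not matter. By duality the two conditions express the vanishing of real uniformly finite homology \cite{BW} in degrees 0 and 1, but we will not use this.

\begin{proposition}
An infinite finitely generated group $A$ is expanding in each of the following cases.
\begin{itemize}
\item[(a)] $A$ has property (T).
\item[(b)] $A$ is generated by non-amenable subgroups $B_1,\dots,B_k$, $k\geq2$, such that $B_i$ commutes with $B_{i+1}$ for each $i<k$.
\end{itemize}
\end{proposition}

\begin{proof}
In both cases $A$ is non-amenable. If (E1) fails for every $\ell$, there are cochains $z_n$ at distance 1 from $d\ell^1$ with $\|z_n\|_1\leq2$ and $\kappa_n(z_n)\leq1/n$. Let $\mathcal L$ be an ultrapower of $\ell^1(A)$, with $A$ acting by right translations. It is an $L^1$ space \cite{He}. For a generator $s$, the functions $g\mapsto z_n(g,gs)$ define a vector $b(s)\in\mathcal L$. Since $\kappa_n(z_n)\to0$, the map $b$ respects every relation and extends to a cocycle on $A$. The associated affine isometric action has no fixed point, because a fixed point would give functions $u_n$ with $\|z_n-du_n\|_1\to0$ along the ultrafilter.

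By \cite[Theorem A]{BGM}, a group of isometries of an $L^1$ space with a bounded orbit has a fixed point. In case (a) the orbits are bounded, since the $L^1$ metric is conditionally of negative type (\cite[\S2.10]{BHV}). This is a contradiction.

In case (b), each $B_i$ contains a finite set $\Sigma$ such that $\|\xi\|\leq M\max_{s\in\Sigma}\|s\xi-\xi\|$ on $\ell^1(A)$, and hence on $\mathcal L$. So $B_i$ has at most one fixed point. If $t$ commutes with $B_i$, then $sb(t)-b(t)=tb(s)-b(s)$ for $s\in\Sigma$, which bounds $\|b(t)\|$ independently of $t$. Thus $b$ is bounded on each $B_j$, and each group $B_iB_{i+1}$ has a fixed point. By uniqueness these points coincide, so $A$ has a fixed point, again a contradiction.
\end{proof}

For mapping class groups one applies (b) to subgroups generated by two intersecting Humphries twists.

It is essential for us to pass from $p=1$ to some $p>1$. An operator has \emph{finite propagation} if it enlarges supports by a bounded distance.

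\begin{proposition}
Let $Y$ be a Cayley graph of an expanding group. There is an $\ell$ such that for every $p>1$ close enough to $1$ there is a bounded linear operator $U$ from $\ell^p$ cochains to $\ell^p(Y)$ with the following properties.
\begin{itemize}
\item[(a)] $Udu=u$.
\item[(b)] $\|z-dUz\|\lesssim\kappa_\ell(z)$.
\item[(c)] $\rho(Uz)\lesssim\rho(z)+\kappa_\ell(z)$.
\item[(d)] $U$ is a norm limit of operators of finite propagation.
\end{itemize}
\end{proposition}

\begin{proof}
Let $k$ be the valence of $Y$ and let $L=1-d^*d/2k$ be the lazy random walk operator. It has norm 1 on $\ell^1$, and norm less than 1 on $\ell^2$ by non-amenability. By interpolation it has norm less than 1 on $\ell^p$ for $1<p\leq2$. So $U=\frac1{2k}\sum_{j\geq0}L^jd^*$ satisfies (a) and (d). The operator $1-dU$ is bounded and kills $d\ell^p$. Therefore (b) will follow from the $\ell^p$ version of (E1), which we now prove. In this argument the implied constants do not depend on $p\in(1,2]$.

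The space $d\ell^p$ is closed by (a), so we may assume that $z\neq0$ has least norm in $z+d\ell^p$. Then $f=\operatorname{sign}(z)|z|^{p-1}$ has zero net flow at every vertex. Put
\[
m(x)=\sum_a(2k)^{-d(x,a)}|z(a)|,\qquad w=m^{p-1},\qquad \delta=(2k)^{p-1}-1,
\]
where the sum is over the edges. We take $p$ so close to 1 that $\delta\leq1$. By Schur's test $\|m\|_p\lesssim\|z\|_p$. The values of $w$ at adjacent vertices have ratio at most $1+\delta$. For an edge $a$ let $w(a)$ be the smaller of the values at its endpoints, so that $|f(a)|\leq w(a)$.

If $\gamma$ is a closed path of length at most $\ell$ starting at $x$, then
\[
|(wz)(\gamma)-w(x)z(\gamma)|\lesssim\delta\, w(x)\sum_{a\in\gamma}|z(a)|.
\]
By H\"older's inequality $\|wz\|_1\lesssim\|z\|_p^p$ and
\[
\sum_\gamma|(wz)(\gamma)|\lesssim E:=\|z\|_p^{p-1}\kappa_\ell(z)+\delta\|z\|_p^p,
\]
where $\kappa_\ell$ is taken with exponent $p$. Note that $0<E\lesssim\|z\|_p^p$. By (E1) there is a finitely supported $u$ with $\|wz-du\|_1\lesssim E$, and by (E0) we have $\|u\|_1\lesssim\|z\|_p^p$.

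The cochain $g=f/w$ is bounded by 1. Its net flow at $x$ is equal to $\sum_ag(a)(1-w(a)/w(x))$, summed over the edges at $x$, so it is at most $k\delta$ in absolute value. Hence
\[
\|z\|_p^p=\langle g,wz\rangle\leq\|wz-du\|_1+k\delta\|u\|_1\lesssim\|z\|_p^{p-1}\kappa_\ell(z)+\delta\|z\|_p^p.
\]
For $p$ close to 1 the last term can be absorbed, and $\|z\|_p\lesssim\kappa_\ell(z)$. This proves (b).

Finally let $v=\dist(Uz,\Z)$. Then $|dv|\leq\dist(z,\Z)+|z-dUz|$, and $\|v\|\lesssim\|dv\|$ by (a). This gives (c).
\end{proof}

Amenable subsets may separate an expanding group, but amenable subgroups do not.

\begin{lemma}
Let $Y$ be a Cayley graph of an expanding group $A$, let $C<A$ be amenable and let $r\geq0$. Then exactly one component of $Y-N_r(C)$ has its complement in a bounded neighborhood of $C$. We call it the \emph{large component}. It is $C$-invariant.
\end{lemma}

\begin{proof}
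The edges leaving $N_r(C)$ form finitely many $C$-orbits, and each enters one component. So there are finitely many orbits of components, and the stabilizer $C_E<C$ of a component $E$ has finitely many orbits on the boundary edges of $E$. Let $\Sigma$ be a set of representatives for these orbits.

Let $F$ run through a right F\o lner sequence of $C_E$, and let $z$ be the restriction of $d1_E$ to $F\Sigma$. With $p=1$ we have $\|z\|\leq|\Sigma||F|$ and $\kappa_\ell(z)=o(|F|)$. So there is a $u$ with $\|z-du\|=o(|F|)$ and $\|u\|\leq M'|F|$, where $M'$ does not depend on $F$.

Suppose that $x_1,\dots,x_m\in E$ and $y_1,\dots,y_m\notin E$ lie in distinct $C_E$-orbits, and join $x_i$ to $y_i$ by a path $\gamma_i$. For all but $o(|F|)$ elements $c\in F$ we have $z(c\gamma_i)=-1$ and $|(z-du)(c\gamma_i)|\leq1/2$, so that $|u(cx_i)|+|u(cy_i)|\geq1/2$. It follows that $m\leq2M'$. Thus $E$ or $Y-E$ consists of finitely many $C_E$-orbits. Since $C$ has infinite index, the first alternative cannot hold for all components, and the second cannot hold for two of them.
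\end{proof}

To pass from geometry to algebra we will use structure trees. An \emph{$n$-cut} of a graph is a set of vertices with at most $n$ boundary edges. It is \emph{tight} if it and its complement are non-empty and connected.

\begin{proposition}[{\cite[Proposition 4.1]{TW}, \cite[II.1 and II.2.20]{DD}}]
Let a group act on a connected graph $\Lambda$, not necessarily locally finite, and let $n\geq1$.
\begin{itemize}
\item[(a)] Each edge is in the boundary of only finitely many tight $n$-cuts.
\item[(b)] The group acts on a tree $T^*$, and there is an equivariant map $\nu$ from the vertices of $\Lambda$ to those of $T^*$, such that the preimages of the half-trees are distinct tight $n$-cuts and every $n$-cut is a finite Boolean combination of them.
\end{itemize}
\end{proposition}

\section{An index for operators on nilpotent groups}

In this section $W$ is a Cayley graph of a virtually nilpotent group and $1<p\leq2$. Let $M>0$ and let $\eta(r)$ be a function decreasing to 0. We say that a linear operator $P$ on $\ell^p(W)$ is \emph{$(M,\eta)$-admissible} if
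\begin{itemize}
\item[(A1)] $\|P\|\leq M$, and $\|1_EP1_F\|\leq\eta(r)$ whenever $d(E,F)\geq r$;
\item[(A2)] $\|dP\phi\|\leq M\|d\phi\|$ for all $\phi$;
\item[(A3)] $\rho(P\phi)\leq M(\rho(\phi)+\|d\phi\|)$ for all $\phi$.
\end{itemize}
For $x\in W$ and an integer $t\geq1$ put
\[
\phi_{x,t}(y)=\min\{1,\max\{0,5-d(x,y)/t\}\}.
\]
Let $\chi_{x,t}$ be the multiple of $\max\{0,t-d(x,\cdot)\}$ whose sum is 1, and let $V=|B(x,t)|$. Balls in $W$ are doubling, so $\chi_{x,t}\lesssim1/V$ and
\begin{equation}\tag{2.1}
\|\phi_{x,t}\|\lesssim V^{1/p},\qquad\|d\phi_{x,t}\|\lesssim V^{1/p}/t,\qquad|\langle g,\chi_{x,t}\rangle|\lesssim V^{-1/p}\|g\|.
\end{equation}

\begin{theorem}
There is a $t_0$, depending only on $W,p,M,\eta$, with the following property. For every $(M,\eta)$-admissible $P$ there is an integer $\ind P$ such that
\[
|\langle P\phi_{x,t},\chi_{x,t}\rangle-\ind P|\leq1/10\qquad\text{for all }x\in W\text{ and }t\geq t_0.
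\]
\end{theorem}

\begin{proof}
All estimates are for $t\to\infty$ and are uniform in $x$ and $P$. Put $g=P\phi_{x,t}$, $a(x,t)=\langle g,\chi_{x,t}\rangle$ and $\delta=\dist(g,\Z)$, and write $B_s=B(x,s)$. We show first that $a(x,t)$ is close to an integer.

Some ball $F=B_s$ with $4t\leq s<5t$ has $O(V/t)$ boundary edges. By (A3), $\rho(P1_F)^p=O(V/t)$. The function $\phi_{x,t}-1_F$ vanishes on $B_{4t}$, so by (A1) the norm of $g-P1_F$ on $B_{3t}$ is $O(\eta(t)V^{1/p})$. Together with (A2) this gives
\begin{equation}\tag{2.2}
\sum_{B_{3t}}\delta^p=o(V),\qquad\|dg\|=O(V^{1/p}/t).
\end{equation}

Let $\Theta:\R\to\R$ be the 3-Lipschitz function that equals $n$ on $[n-\frac13,n+\frac13]$ for each $n\in\Z$, and let $\tilde g=\Theta\circ g$. If $d\tilde g\neq0$ on an edge, then either $|dg|\geq1/6$ on that edge or $\delta\geq1/6$ at an endpoint. By (2.2) this happens for $o(V)$ edges of $B_{3t}$. Since $p>1$, H\"older's inequality gives
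\[
\sum_{\text{edges of }B_{3t}}|d\tilde g|\leq3\|dg\|\cdot o(V)^{1-1/p}=o(V/t).
\]

We now use the Poincar\'e inequality that holds in any group (compare \cite{Kl}). For each group element $b$ of length at most $2t$ fix a geodesic word, and use it to join $y$ to $yb$ for every $y\in B_t$. These paths stay in $B_{3t}$, and for given $b$ each oriented edge is used at most $2t$ times. Therefore
\[
\sum_{y,y'\in B_t}|\tilde g(y)-\tilde g(y')|\leq4t\,|B_{2t}|\sum_{\text{edges of }B_{3t}}|d\tilde g|=o(V^2).
\]
We have $|g-\tilde g|\leq4\delta$, and $\sum_{B_t}\delta=o(V)$ by (2.2). So the same estimate holds for $g$. Averaging over $y'$ with the weight $\chi_{x,t}$ we get $\sum_{y\in B_t}|g(y)-a(x,t)|=o(V)$. Hence
\[
\dist(a(x,t),\Z)\leq\frac1V\sum_{y\in B_t}\big(|g(y)-a(x,t)|+\delta(y)\big)=o(1).
\]

If we replace $x$ by a neighbor, or $t$ by $t+1$, then $\phi_{x,t}$ changes by $O(1/t)$ and $\chi_{x,t}$ by $O(1/(tV))$, in both cases at $O(V)$ points. So $a(x,t)$ changes by $O(1/t)$. Since $W$ is connected, the integer nearest to $a(x,t)$ is the same for all $x$ and all large $t$.
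\end{proof}

By (2.1) we have the following criterion:
\begin{equation}\tag{2.3}
\parbox{0.8\textwidth}{if $\|P\phi_{x,t}-\phi_{x,t}\|\leq M'\|d\phi_{x,t}\|$ for some $x$ and some $t\geq t_0$ that is large enough in terms of $M'$, then $\ind P=1$.}
\end{equation}

\section{Graphs of groups}

Let $T$ be the Bass--Serre tree of $G=\pi_1(\Gamma,\A)$. We orient its edges equivariantly and write $e^-,e^+$ for the endpoints of $e$. We use the following model for the tree of spaces. Choose generating sets of the vertex groups that contain the images of generating sets of the edge groups. For each vertex $v$ of $T$ take a copy $X_v$ of the Cayley graph of its group, and for each edge $e$ take a copy $W_e$ of the Cayley graph of its group. There are embeddings $y\mapsto y^\pm$ of $W_e$ onto cosets in $X_{e^\pm}$. We join $y^-$ to $y^+$ by an edge, which we call a \emph{rung}.

The result is a connected graph $X$ on which $G$ acts properly and cocompactly. When we measure distances in $X$ we identify $y\in W_e$ with $y^-$. The spaces $X_v$ and $W_e$ are uniformly embedded in $X$, with a common bound on distortion. Removing the rungs of $e$ cuts $X$ into two \emph{half-spaces}. We denote by $\W$ the disjoint union of the graphs $W_e$.

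\begin{theorem}
Let $G=\pi_1(\Gamma,\A)$ and $G'=\pi_1(\Gamma',\A')$, where all vertex groups are expanding and all edge groups are virtually nilpotent. Then a quasi-isometry $G\to G'$ sends each vertex space to within Hausdorff distance $D$ of a vertex space, where $D$ depends only on the graphs of groups and the quasi-isometry constants.
\end{theorem}

\begin{proof}
We use primes for the objects attached to $G'$. Let $\psi:X\to X'$ be the quasi-isometry and let $\bar\psi$ be a quasi-inverse. Fix $p>1$ and $\ell\geq4$ such that Proposition 1.3 holds for all the vertex groups.

For $\phi\in\ell^p(\W)$ let $S\phi$ be the cochain that equals $\phi(y)$ on the rung $y^-y^+$ and vanishes on the vertex spaces. A closed path crosses the rungs of a given edge $e$ equally often in both directions. If the path is short, the rungs it crosses are close to each other in $W_e$. So for every fixed $\ell'$
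\begin{equation}\tag{3.1}
\kappa_{\ell'}(S\phi)\lesssim\|d\phi\|.
\end{equation}

For an $\ell^p$ cochain $z$ on $X$, let $Uz\in\ell^p(X)$ be obtained by applying Proposition 1.3 in each vertex space. Define $Nz\in\ell^p(\W)$ by
\[
Nz(y)=(z-dUz)(y^-y^+).
\]
The operator $N$ is bounded, and it is a norm limit of operators of finite propagation in $X$. We claim that
\begin{gather}
NS=1,\qquad Nd=0,\tag{3.2}\\
\|dNz\|\lesssim\kappa_\ell(z),\qquad\rho(Nz)\lesssim\rho(z)+\kappa_\ell(z),\tag{3.3}\\
\|z-dUz-SNz\|\lesssim\kappa_\ell(z).\tag{3.4}
\end{gather}
Indeed $US=0$ and $Ud=1$, which gives (3.2). The cochain in (3.4) is the restriction of $z-dUz$ to the vertex spaces, so (3.4) is Proposition 1.3(b). An edge $yy'$ of $W_e$ determines a square in $X$ made of two rungs and two edges of vertex spaces. Up to sign, $Nz(y)-Nz(y')$ is the sum of $z$ around this square minus the values of $z-dUz$ on those two edges. This gives the first inequality of (3.3). The second follows from Proposition 1.3(c).

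We define
\[
Q_\psi=N\psi^*S':\ell^p(\W')\to\ell^p(\W),
\]
and similarly $Q_{\bar\psi}=N'\bar\psi^*S$.

\begin{lemma}
The operator $Q_\psi$ is bounded and satisfies (A2) and (A3). There is a function $\eta$ decreasing to $0$ such that $\|1_EQ_\psi1_F\|\leq\eta(r)$ whenever $d(\psi E,F)\geq r$ in $X'$. Moreover
\[
\|Q_{\bar\psi}Q_\psi\phi-\phi\|\lesssim\|d\phi\|.
\]
All these bounds depend on $\psi$ only through its constants.
\end{lemma}

\begin{proof}
Properties (A2) and (A3) follow by combining (3.1), (1.1) and (3.3). The statement about $\eta$ follows by approximating $N$ by operators of finite propagation.

Let $z=\psi^*S'\phi$. By (3.4), $SNz=z-dUz+\epsilon$ with $\|\epsilon\|\lesssim\|d\phi\|$. We apply $N'\bar\psi^*$, which kills coboundaries, and find that $Q_{\bar\psi}Q_\psi\phi$ differs from $N'\bar\psi^*\psi^*S'\phi$ by $O(\|d\phi\|)$. By (1.2), (3.1) and (3.2), the latter differs from $N'S'\phi=\phi$ by $O(\|d\phi\|)$.
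\end{proof}

\begin{lemma}
There is a uniform $D_1$ such that for each edge $e'$ of $T'$ there is an edge $e$ of $T$ with $W'_{e'}\subset N_{D_1}(\psi W_e)$.
\end{lemma}

\begin{proof}
Write $W'=W'_{e'}$. For a set $I$ of edges of $T$ let $\W_I=\bigcup_{e\in I}W_e$, and consider the operator
\[
P_I=1_{W'}\,Q_{\bar\psi}\,1_{\W_I}\,Q_\psi\qquad\text{on }\ell^p(W').
\]
Restricting a function to a union of components of $\W$ or $\W'$ does not increase $\|\phi\|$, $\|d\phi\|$ or $\rho(\phi)$. So $P_I$ satisfies (A2) and (A3). Sets $E,F$ that are far apart in $W'$ are far apart in $X'$. To obtain (A1), split $\W_I$ into the points whose image under $\psi$ is closer to $E$ than to $F$ and the remaining points. Then apply Lemma 3.2 to $Q_\psi$ on the first part and to $Q_{\bar\psi}$ on the second. Thus all the $P_I$ are admissible with the same constants. There are finitely many graphs $W'$ up to isomorphism, so one $t_0$ works in Theorem 2.1 for all $I$ and $e'$.

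Fix $x_0\in W'$ and put $a_I=\langle P_I\phi_{x_0,t_0},\chi_{x_0,t_0}\rangle$. Then $a_I=\sum_{e\in I}a_{\{e\}}$, and each $a_I$ is within $1/10$ of $\ind P_I$. When $I$ is the set of all edges the index is 1, by Lemma 3.2 and (2.3). Suppose that $\ind P_{\{e\}}=0$ for every $e$. Then the partial sums of $\sum_ea_{\{e\}}$ move in steps of at most $1/10$ from 0 to a limit which is at least $9/10$. One of them lies in $[0.4,0.5]$, which is impossible.

So $\ind P_{\{e\}}\neq0$ for some $e$. The index does not depend on the base point. Hence for \emph{every} $x\in W'$ we have
\[
\tfrac9{10}\leq|\langle P_{\{e\}}\phi_{x,t_0},\chi_{x,t_0}\rangle|\lesssim V^{-1/p}\|1_{W_e}Q_\psi\phi_{x,t_0}\|\lesssim\eta\big(d(\psi W_e,\operatorname{supp}\phi_{x,t_0})\big).
\]
This bounds the distance from $x$ to $\psi W_e$.
\end{proof}

We can now finish the proof of the theorem. Fix a vertex $v$ of $T$. Let $e'$ be an edge of $T'$, let $e$ be given by Lemma 3.3, and let $e_1$ be the edge at $v$ in the direction of $e$. Every path from $X_v$ to $W_e$ meets the coset in $X_v$ that corresponds to $e_1$. Let $E$ be the large component of the complement of the $r$-neighborhood of this coset in $X_v$ (Lemma 1.4). If $r$ is large, then $\psi(E)$ is far from $W'_{e'}$. Since $E$ is connected, $\psi(E)$ lies in one half-space of $e'$. Every point of $X_v$ is at bounded distance from $E$. There are finitely many orbits of pairs $(v,e_1)$, so there is a uniform $D_2$ such that $\psi(X_v)$ lies in the $D_2$-neighborhood of a half-space of $e'$. We direct $e'$ towards that half-space.

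Edge groups have infinite index in vertex groups, so $X_v$ is not in a bounded neighborhood of any $W_e$. By Lemma 3.3, $\psi(X_v)$ is not in a bounded neighborhood of any $W'_{e'}$. Hence the direction of each edge is well defined, and no vertex of $T'$ has two outgoing edges. There is no infinite directed ray either, since the half-spaces along it would recede from any point of $\psi(X_v)$. So some vertex $w$ has no outgoing edge, and $\psi(X_v)\subset N_{D_2}(X'_w)$.

In the same way $\bar\psi(X'_w)$ lies in a uniform neighborhood of some $X_{v_1}$. Then $X_v$ is in a bounded neighborhood of $X_{v_1}$, which forces $v_1=v$. The theorem follows.
\end{proof}

Quasi-isometries need not preserve adjacency in $T$, as free products show. So in the next theorem we have to build a new tree.

\begin{theorem}
Let $G=\pi_1(\Gamma,\A)$, where all vertex groups are expanding and all edge groups are virtually nilpotent. If $H$ is quasi-isometric to $G$, then $H$ has a non-trivial decomposition $H=\pi_1(\Delta,\B)$ in which each edge group is quasi-isometric to an edge group of $\Gamma$, and each vertex group is quasi-isometric to a vertex or edge group of $\Gamma$. Every vertex group of $\Gamma$ occurs, up to quasi-isometry.
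\end{theorem}

\begin{proof}
Let $f:X\to H$ be a quasi-isometry with quasi-inverse $\bar f$. The maps $\psi_h=\bar f\circ h\circ f$, $h\in H$, are quasi-isometries of $X$ with uniform constants. Distinct vertex spaces are at infinite Hausdorff distance, so Theorem 3.1 gives an action of $H$ on the vertex set $VT$. Put
\[
Z_v=\bigcup_{h\in H}hf(X_{h^{-1}v}).
\]
Then $hZ_v=Z_{hv}$, the set $Z_v$ is uniformly close to $f(X_v)$, and each ball of $H$ meets $Z_v$ for finitely many $v$.

Suppose that a group acts properly and cocompactly on a graph and permutes a locally finite indexed family of non-empty subsets. Then there are finitely many orbits of indices, and the stabilizer of an index acts cocompactly on the corresponding set. This is because the pairs formed by an index and a point of its set fall into finitely many orbits. We apply this to the sets $Z_v$, to the non-empty sets $N_r(Z_v)\cap N_r(Z_w)$, and to the analogous families in $X$. We find that $H_v$ is finitely generated and quasi-isometric to $G_v$, and that $H_v\cap H_w$ is finitely generated and quasi-isometric to $G_v\cap G_w$.

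For $v\neq w$ the group $G_v\cap G_w$ is virtually nilpotent. Let $\deg(v,w)$ be its degree of growth. By the above, this function is $H$-invariant. A \emph{$k$-class} is a class of the equivalence relation on $VT$ generated by $\deg(v,w)\geq k$. So $H$ permutes the $k$-classes. They are the vertex sets of the subtrees that remain when we delete the edges of $T$ of degree less than $k$. We prove the following by descending induction on $k$.

\smallskip
\emph{The stabilizer $H_K$ of a $k$-class $K$ acts on a tree $T_K$ whose vertex set contains $K$ equivariantly. The stabilizers of the edges and of the other vertices are quasi-isometric to edge groups of $\Gamma$.}
\smallskip

For large $k$ the classes are points. Let $K$ be a $k$-class, which we may assume is not a $(k+1)$-class. Let $\bar T$ be the tree obtained from $K$ by collapsing the $(k+1)$-classes. Fix $R$ such that $d(Z_v,Z_w)\leq R$ whenever $v,w$ are adjacent in $T$. A \emph{link} is a pair $v,w\in K$ lying in different $(k+1)$-classes, with $\deg(v,w)=k$ and $d(Z_v,Z_w)\leq R$. Let $\Lambda$ be the graph with the same vertices as $\bar T$ and one edge for each link. It contains $\bar T$, and $H_K$ acts on it with finitely many orbits of edges.

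Let $e$ be an edge of $\bar T$ and consider the links $v,w$ that it separates. For each of them $X_v$ and $X_w$ meet a ball of uniform radius centered on $W_e$. The group $G_v\cap G_w$ is contained in $G_e$ and has the same degree of growth, so it has finite index in $G_e$. The pairs of vertices with these two properties form finitely many $G_e$-orbits, and each orbit is finite. Their number depends only on the $G$-orbit of $e$. So there is an $n$ such that both sides of every edge of $\bar T$ are tight $n$-cuts of $\Lambda$.

Let $T^*$ and $\nu$ be given by Proposition 1.5. Any two vertices of $\Lambda$ are separated by an $n$-cut, so $\nu$ is injective. By Proposition 1.5(a), the stabilizer of an edge of $T^*$ is commensurable with $H_v\cap H_w$ for a link $v,w$ in the boundary of the corresponding cut. It is therefore quasi-isometric to an edge group of $\Gamma$.

We claim that a vertex $q$ of $T^*$ outside the image of $\nu$ has finite valence, so that its stabilizer is also of this kind. There are finitely many orbits of tight $n$-cuts, so for some $m$ each is a Boolean combination of at most $m$ preimages of half-trees. Suppose that $q$ has infinite valence. Its branches partition the vertices of $\Lambda$ into infinitely many non-empty $n$-cuts $E_i$. For each edge of $\bar T$, exactly one side lies in a union of at most $m$ of the $E_i$. We call that side small and direct the edge away from it. No vertex has two outgoing edges, so there are two cases.

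If there is an infinite directed ray, the small sides along it increase and exhaust $\Lambda$. Then there are at most $m$ sets $E_i$. Otherwise all edges point towards one vertex, which lies in $E_1$, say. Then the complement of $E_1$ is covered by the small sides of the at most $n$ edges of $\bar T$ that leave $E_1$. Again there are finitely many $E_i$, and the claim follows.

We now subdivide edges to remove inversions, and replace each vertex $\nu(K')$ of $T^*$, where $K'$ is a $(k+1)$-class, by the tree $T_{K'}$. This can be done equivariantly provided the stabilizer $L$ of each edge at $\nu(K')$ fixes a vertex of $T_{K'}$. A finite index subgroup of $L$ fixes some $v\in K$. So $L$ lies in a bounded neighborhood of $Z_v$, and also of $\bigcup_{w\in K'}Z_w$. Let $v'$ be the vertex of $K'$ nearest to $v$ in $T$. Every path from $X_v$ to $\bigcup_{w\in K'}X_w$ meets $X_{v'}$, so $L$ lies in a bounded neighborhood of $Z_{v'}$. By local finiteness the orbit $Lv'$ is finite, so $L$ has a fixed vertex in $T_{K'}$. This completes the induction.

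For $k=0$ we obtain an action of $H$ on a tree containing $VT$. Edge stabilizers are amenable, so $v$ is the only fixed point of $H_v$. Hence $H$ has no fixed point, and its minimal subtree contains $VT$. Since $H$ is finitely generated, the quotient of this subtree is a finite graph of groups. It is the required $(\Delta,\B)$.
\end{proof}

\begin{corollary}
Let $A,B$ be infinite Kazhdan groups and let $C$ be virtually nilpotent. Every group quasi-isometric to $A*_CB$ or to $A*_C$ splits over a virtually nilpotent group quasi-isometric to $C$.
\end{corollary}

\begin{proof}
This follows from Proposition 1.2, Theorem 3.4 and Gromov's theorem that groups of polynomial growth are virtually nilpotent \cite{G1}.
\end{proof}

For the last assertion of the next theorem we need the algebraic torus theorem of Dunwoody and Swenson \cite{DS}. It says that a finitely generated group with a virtually polycyclic codimension-one subgroup is virtually polycyclic, or maps onto a non-elementary Fuchsian group with virtually polycyclic kernel, or splits over a virtually polycyclic group.

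\begin{theorem}
Suppose that $G$ splits over a virtually nilpotent group $C$, and let $e$ be the corresponding edge of the Bass--Serre tree. Suppose that the stabilizer of each endpoint of $e$ has an expanding subgroup containing $C$. If $f:G\to H$ is a quasi-isometry, then $f(C)$ is at finite Hausdorff distance from a virtually nilpotent codimension-one subgroup of $H$. In particular a finite index subgroup of $H$ splits over a virtually polycyclic group.
\end{theorem}

\begin{proof}
Write $W=W_e$ and let $\Omega^\pm$ be the two half-spaces of $e$. We choose the generating sets so that the Cayley graphs $Y^\pm$ of the two expanding subgroups are $C$-invariant subgraphs of $X_{e^\pm}$ containing the two copies of $W$. Let $X_0$ be the union of $Y^+$, $Y^-$ and the rungs of $e$.

We define $S$ and $N$ as before, but for the single edge $e$, using the operators $U$ of $Y^\pm$. So $Nz\in\ell^p(W)$ depends only on the restriction of $z$ to $X_0$, and (3.1), (3.2) and (3.3) hold with the same proofs.

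We regard $f$ as defined on $X$, and put $\psi_h=\bar f\circ h\circ f$, $Q_h=N\psi_h^*S$ and $P_h=Q_{h^{-1}}Q_h$. As in Lemma 3.3, the operators $P_h$ are admissible with uniform constants, and if $\ind P_h\neq0$ then $W$ lies in a uniform neighborhood of $\psi_hW$. So there is a $D$ such that
\begin{equation}\tag{3.5}
\ind P_h\neq0\ \text{ and }\ \ind P_{h^{-1}}\neq0\quad\Longrightarrow\quad d_{\rm Haus}(\psi_hW,W)\leq D.
\end{equation}
We call $h$ \emph{close} if $d_{\rm Haus}(\psi_hW,W)\leq D$, and we take $D$ so large that $1$ is close.

Let $E^\pm$ be the large component of the complement of the $r$-neighborhood of the copy of $W$ in $Y^\pm$. We fix $r$ so large that, for all close $g$ and $s$, the distance from $W$ to $\psi_g(E^\pm)$ and to $\psi_{gs}(E^\pm)$ is large compared with the constants of $f$. In particular each of these sets lies in a single half-space. We say that $h$ \emph{preserves sides} if $\psi_h(E^\pm)\subset\Omega^\pm$. The identity preserves sides.

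\smallskip
\emph{Step 1. If $d_{\rm Haus}(\psi_hW,W)<\infty$ and both $h$ and $h^{-1}$ preserve sides, then $h$ is close.}

In this step constants may depend on $h$. For $x\in X_0$ let $\sigma(x)$ be a point of $W$ nearest to $\psi_hx$. The restriction of $\sigma$ to $W$ is a quasi-isometry of $W$. The function $\beta=1_{\Omega^+}\circ\psi_h-1_{\Omega^+}$ on $X_0$ vanishes on $E^\pm$, so it is supported in a bounded neighborhood of $W$. For $\phi\in\ell^p(W)$ consider the following cochain on $X_0$:
\[
\psi_h^*S\phi-S(\phi\circ\sigma)-d\big(\beta\cdot(\phi\circ\sigma)\big).
\]
It is supported in a bounded neighborhood of $W$. Its value on an edge $xy$ is a linear combination, with bounded coefficients, of the values of $\phi$ near $\sigma(x)$. This combination vanishes on constants, because $S1=d1_{\Omega^+}$. So the cochain has norm $O(\|d\phi\|)$. Applying $N$ we get $\|Q_h\phi-\phi\circ\sigma\|=O(\|d\phi\|)$.

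The same holds for $h^{-1}$, with a quasi-inverse of $\sigma$ in place of $\sigma$. Hence $\|P_h\phi-\phi\|=O(\|d\phi\|)$. Taking $t$ large in (2.3) we get $\ind P_h=1$. Likewise $\ind P_{h^{-1}}=1$, so (3.5) applies.

\smallskip
\emph{Step 2. Construction of the subgroup.}

Fix $o\in W$ and a large $R$. The \emph{type} of $c\in C$ is the map $x\mapsto f(co)^{-1}f(cx)$ on the ball $B(o,R)$ of $X$. There are finitely many types. Let $J$ be generated by the symmetric set of elements $s=f(co)f(c'o)^{-1}$, where $c$ and $c'$ have the same type. Then $f(W)$ lies in finitely many cosets $Jh$.

For such a generator we have $sf(c'x)=f(cx)$ on $B(o,R)$. So on $B(c'o,R)$ the map $\psi_s$ is uniformly close to the isometry $cc'^{-1}$. If $R$ is large compared with $t$, the local form of (1.2) gives
\[
\|Q_s\phi_{co,t}-\phi_{c'o,t}\|\lesssim\|d\phi_{o,t}\|.
\]
The same holds for $s^{-1}$ with $c$ and $c'$ exchanged. The constants do not depend on $t$ or $R$. We choose first $t$ and then $R$ large. By (2.3) and (3.5), every generator $s$ is then close. We also take $R$ so large that $B(o,R)$ meets both $E^+$ and $E^-$.

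We show by induction on word length that every $h\in J$ is close and preserves sides. Let $h=gs$, where $s$ is a generator as above and $g$ is shorter than $h$. Pick $q\in E^\pm\cap B(c'o,R)$. Then $\psi_h(q)$ is uniformly close to $\psi_g(cc'^{-1}q)$, which is a point of $\psi_g(E^\pm)\subset\Omega^\pm$. By the choice of $r$ it follows that $h$ preserves sides. The same argument applies to $h^{-1}$. Since $g$ and $s$ are close, $d_{\rm Haus}(\psi_hW,W)$ is finite. By Step 1, $h$ is close.

It follows that $J$ is at finite Hausdorff distance from $f(W)$. So $J$ is finitely generated and quasi-isometric to $C$, and it is virtually nilpotent by \cite{G1}.

\smallskip
\emph{Step 3. The subgroup $J$ has codimension one.}

For large $r_1$ the map $\bar f$ sends each component of $H-N_{r_1}(J)$ into a single half-space. Let $O$ be the union of the components that meet $Jf(E^+)$. This set is $J$-invariant, and its boundary edges form finitely many $J$-orbits. Since $J$ preserves sides we have $\bar f(O)\subset\Omega^+$, so $O$ is disjoint from $f(E^-)$. Thus both $O$ and its complement contain points arbitrarily far from $J$, and $J$ has codimension one.

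Finally, $H$ is non-amenable, and a non-elementary Fuchsian group virtually splits over a trivial or cyclic group. So the last assertion follows from \cite{DS}.
\end{proof}

\section{Questions}

Question 2 of \cite{P1} asks whether a group of asymptotic dimension at least $n$ must split if it is coarsely separated by a set of asymptotic dimension at most $n-2$. A wreath product shows that no gap in dimension is enough by itself. The fixed point argument below is a special case of one of Cornulier and Kar \cite{CK}.

\begin{proposition}
Let $n\geq2$, $Q=SL_{n+1}(\Z)$ and $G=A_5\wr Q$. Then $G$ has asymptotic dimension at least $n$ and is coarsely separated by a subset of asymptotic dimension $0$, but no finite index subgroup of $G$ splits.
\end{proposition}

\begin{proof}
The group $G$ contains $\Z^n$. The subgroup $B=\bigoplus_QA_5$ is locally finite, so it has asymptotic dimension 0. For the standard generators, a path along which the coordinate at $1\in Q$ changes must meet $B$. So $B$ coarsely separates $G$.

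Every non-trivial subgroup of $B$ that is normal in $G$ equals $B$. Hence a finite index subgroup of $G$ has the form $B\rtimes Q_0$. It is generated by $Q_0$ and a finite subgroup $F<B$. Let it act on a tree without inversions. The Kazhdan group $Q_0$ has a fixed point, and so does $F$. Suppose that their fixed subtrees are disjoint, and let $a$ be the first edge of the bridge from ${\rm Fix}(Q_0)$ to ${\rm Fix}(F)$. For $q\in Q_0$ the group $\langle F,qFq^{-1}\rangle$ is finite, so ${\rm Fix}(F)$ meets $q\,{\rm Fix}(F)$. This forces $qa=a$, so $Q_0$ fixes $a$, a contradiction.
\end{proof}

Among the results above, Lemma 1.4 holds for all amenable subgroups and Lemma 3.2 for all finitely generated edge groups. The proof of Theorem 2.1, on the other hand, depends on the doubling of balls.

\begin{question}
Does Theorem 3.1 hold for polycyclic edge groups? Does it hold for all amenable edge groups?
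\end{question}

The operator $N$ uses both sides of an edge. To treat JSJ decompositions with hanging surface pieces one would like to use only one.

\begin{question}
Does Theorem 3.6 hold if $C$ is contained in an expanding subgroup on one side only?
\end{question}

By Lemma 1.4 an expanding group has no amenable codimension-one subgroup. A converse would be an analogue of Stallings' theorem with amenable groups in place of finite ones. It would also show that our hypothesis can fail only for algebraic reasons. Related questions about separation by sets of small growth are raised in \cite{BGT2}.

\begin{question}
Let $A$ be finitely presented and non-amenable. If $A$ has no amenable codimension-one subgroup, is $A$ expanding?
\end{question}

\end{document}
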